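\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{remark}[lemma]{Remark}
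\numberwithin{equation}{section}

\title[The residue degree in $p$-adic linear forms]{Removing the residue degree from $p$-adic linear forms in logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J86 (primary), 11D61, 11D59, 11B37 (secondary)}

\begin{document}

\begin{abstract}
Let $\fp$ be a prime ideal of norm $p^f$ in a number field of degree $d$. The bounds of Baker's theory for $\ord_\fp(\alpha_1^{b_1}\cdots\alpha_n^{b_n}-1)$ contain the factor $p^f$. We prove that this factor can be replaced by $p$, while the bound stays linear in the height of each $\alpha_i$ and logarithmic in the $b_i$. We also give a bound that is polynomial in $d$ for fixed $n$ and $p$. As a consequence, the effective bounds for $S$-unit and Thue--Mahler equations involving a given number of primes become essentially linear in the largest rational prime, over every number field.
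\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$, and let $\fp$ be a prime ideal of $K$ of norm $p^f$. Let $\alpha_1,\ldots,\alpha_n\in K^\times$ and $b_1,\ldots,b_n\in\Z$ be such that
\[ \Lambda:=\alpha_1^{b_1}\cdots\alpha_n^{b_n}\neq 1. \]
Write $h$ for the absolute logarithmic Weil height, and choose real numbers
\[ A_i\geq\max(h(\alpha_i),1),\qquad B\geq\max(|b_1|,\ldots,|b_n|,3). \]
The $p$-adic theory of linear forms in logarithms, in the form given to it by Yu \cite{Yu07}, provides the estimate
\begin{equation}\label{eq:yu}
\ord_\fp(\Lambda-1)\leq c(n,d)\,\frac{p^f}{(f\log p)^2}\,A_1\cdots A_n\log B,
\end{equation}
where $c(n,d)$ is explicit, and is bounded by a polynomial in $d$ when $n$ is fixed.

The factor $p^f$ has no counterpart at an archimedean place. It is the cost of passing from the $\alpha_i$ to numbers congruent to $1$ modulo $\fp$, and it is inherited by the applications of \eqref{eq:yu} to Diophantine equations. Since $f$ can be as large as $d$, there are two ways in which one might hope to reduce it.

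\begin{question}\label{q:main}
\begin{enumerate}
\item \textbf{Fixed degree.} Does \eqref{eq:yu} hold with a power of $p$ that does not depend on $n$, $d$ or $f$? In particular, does it hold with the first power, as it does over $\Q$?
\item \textbf{Fixed prime.} For fixed $n$ and $p$, does \eqref{eq:yu} hold with a coefficient that is polynomial, rather than exponential, in $d$?
\end{enumerate}
\end{question}

Both parts have a positive answer.

\begin{theorem}\label{thm:main}
With notation as above, there are effectively computable constants $C_1(n,d)$ and $C_2(n)$ for which the following hold.
\begin{enumerate}[label=(\alph*)]
\item We have
\[ \ord_\fp(\Lambda-1)\leq C_1(n,d)\,\frac{p}{\log p}\,A_1\cdots A_n\log B. \]
\item We have
\[ \ord_\fp(\Lambda-1)\leq C_2(n)\,d^{16n+17}\,\frac{p^n}{\log p}\,A_1\cdots A_n\log B. \]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The field $K$ need not be Galois, the prime $\fp$ may be ramified, and the $\alpha_i$ need be neither $\fp$-adic units nor multiplicatively independent.
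\item Part (a) improves the dependence of \eqref{eq:yu} on $p$ whenever $f\geq 2$. For $f=1$ it gives nothing new. The limits of the method are discussed in Section~\ref{sec:remains}.
\end{enumerate}
\end{remark}

The reason for the gain is that a large residue field comes with many congruences. If $\Lambda$ is close to $1$ at $\fp$, then so are its images under the powers of a Frobenius element $\sigma$. We project to a component on which $\sigma$ is annihilated by a single cyclotomic polynomial $\Phi_r$, of degree $t$ say. There the residues form a group of order at most $\Phi_r(p)\leq(p+1)^t$, and the conjugates of $\Lambda$ give $t$ independent small linear forms. In an estimate for $t$ simultaneous forms, the order of the group of residues appears only with exponent $1/t$.

Our first application is to $S$-unit equations.

\begin{corollary}\label{cor:sunit}
Let $S$ consist of the archimedean places of $K$ together with $s\geq1$ prime ideals, lying over the rational primes $p_1\geq\cdots\geq p_s$. Put $P=p_1$ and $P_3=p_3$, with $P_3=1$ if $s\leq 2$. Let $a,b\in K^\times$ and $H\geq\max(h(a),h(b),1)$. If $ax+by=1$ for $S$-units $x$ and $y$, then
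\[ \max(h(x),h(y))\leq C(K,s)\,P_3(\log P)^{s+2}H\log(2H), \]
where $C(K,s)$ is effectively computable.
\end{corollary}

The gain is also visible in problems posed over $\Z$.

\begin{corollary}\label{cor:thue}
Let $F\in\Z[X,Y]$ be an irreducible binary form of degree at least $3$, and let $\eps>0$. Let $x,y$ be coprime integers such that $F(x,y)$ has at most $s$ distinct prime factors, all at most $P$, where $P\geq2$. Then
\[ \log\max(|x|,|y|)\leq C(F,s,\eps)\,P^{1+\eps}, \]
where $C(F,s,\eps)$ is effectively computable.
\end{corollary}

\begin{corollary}\label{cor:recurrence}
Let $a,b,\alpha,\beta$ be nonzero algebraic integers in $K$, with $\alpha/\beta$ not a root of unity. There are effectively computable constants $c,k_0>0$, depending on these data, such that for all $k\geq k_0$ the integer $\Nm_{K/\Q}(a\alpha^k+b\beta^k)$ is nonzero and has a prime factor larger than $c\sqrt{k}$.
\end{corollary}

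\subsection*{Relation to earlier work}

Refinements of \eqref{eq:yu} are known in which $p^f$ is replaced by, roughly, the order of the group generated by the residues of the $\alpha_i$. They are due to Bugeaud and Laurent \cite{BL96} for two logarithms and to Yu \cite{Yu13} in general. These help when the residues are known in advance to lie in a small subgroup. The closest precursor of our argument is the work of Stewart \cite{Ste13}, who uses the fact that quadratic numbers of norm $1$ reduce, at an inert prime, into a group of order $p+1$. This is the case $r=2$ of the bound $\Phi_r(p)$ above. In Theorem~\ref{thm:main} the residues may generate the full group of order $p^f-1$.

That $t$ simultaneous linear forms lead to an exponent $1/t$ is well known. See Loxton \cite{Lox86} and Philippon and Waldschmidt \cite{PW88}, and for the $p$-adic case Dong \cite{Don95} and Gaudron \cite{Gau14}. Proposition~\ref{prop:simultaneous} below is a variant of their results. We prove it in full because we need its exact dependence on the residues, and no additional logarithms of the heights. The ingredients of that proof are standard: Laurent's interpolation determinants \cite{Lau94}, the polynomials of Feldman and Matveev, an extremal choice of subgroup, and Philippon's zero estimate (see \cite{Wal00} for an account). What is new here is the use of Frobenius conjugates to turn one linear form into several. Comparing a number with its $p$th power, as we do in part (b), is familiar from Dobrowolski \cite{Dob79} and from Tate and Voloch \cite{TV96}.

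For $S$-unit equations, the bound of Gy\H{o}ry and Yu \cite{GY06} is essentially linear in the largest \emph{norm} of a prime ideal in $S$. Le Fourn \cite{LF20} replaced this by the third largest norm, and the appearance of $P_3$ in Corollary~\ref{cor:sunit} comes from his argument. When the primes are inert, that norm is $P_3^d$. Unlike ours, these bounds are linear in $H$, and the constants in \cite{GY06} are explicit. For Thue--Mahler equations, the bound of Bugeaud and Gy\H{o}ry \cite{BG96} involves a power of $P$ that grows with the degree of the splitting field. In Corollary~\ref{cor:recurrence}, using \eqref{eq:yu} in place of Theorem~\ref{thm:main} gives the exponent $1/(d+1)$ instead of $1/2$.

The $abc$ conjecture predicts a bound logarithmic in $P$ in Corollary~\ref{cor:sunit}. A proof of Vojta's conjecture, which contains it, has recently been announced by Alp\"oge; see \cite[\S1.4]{Tur26}. Nothing below depends on that announcement. Note also that the $abc$ inequality, applied to $\Lambda-1$, bounds $\ord_\fp(\Lambda-1)$ only linearly in $B$.

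\subsection*{Plan of the paper}

Section~\ref{sec:background} collects the tools we need. In Section~\ref{sec:simultaneous} we prove the estimate for simultaneous linear forms, and in Section~\ref{sec:frobenius} we deduce Theorem~\ref{thm:main} from it. The three corollaries are proved in Section~\ref{sec:applications}, and Section~\ref{sec:remains} describes what is left open.

\section{Background}\label{sec:background}

\subsection{Valuations and heights}

Fix a prime $p$ and an embedding $\overline{\Q}\subset\CC_p$. Let $v$ be the valuation of $\CC_p$ with $v(p)=1$, and put $|x|_p=p^{-v(x)}$. We use \textbf{Liouville's inequality} in the form
\begin{equation}\label{eq:liouville}
|x|_p\geq e^{-Dh(x)},
\end{equation}
for $x\neq0$ algebraic of degree at most $D$. For $\theta>1/(p-1)$, the $p$-adic logarithm and exponential are mutually inverse isometric isomorphisms between the groups $\{x:v(x-1)\geq\theta\}$ and $\{z:v(z)\geq\theta\}$. Recall also that $v(j!)\leq j/(p-1)$.

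\begin{lemma}\label{lem:power}
For each integer $D\geq1$ there is a positive integer $q\leq4D^2$ with the following property. If $x$ has degree at most $D$ and $v(x-1)>0$, then
\[ v(x^q-1)\geq\max\left(\frac{2}{p-1},\frac1D\right). \]
\end{lemma}

\begin{proof}
We have $v(x-1)\geq1/D$, and the same then holds for every power of $x$. If $p-1\geq2D$, take $q=1$. Otherwise let $q$ be the least power of $p$ with $q\geq2D$, so that $q<2Dp\leq4D^2$. For $v(y-1)>0$ the binomial theorem gives
\[ v(y^p-1)\geq\min\bigl(p\,v(y-1),\,v(y-1)+1\bigr). \]
By induction $v(x^{p^j}-1)\geq\min(p^j/D,\,2/(p-1))$ for all $j\geq0$, and the lemma follows.
\end{proof}

\subsection{Integer-valued polynomials}

Fix an integer $Z\geq1$, and put $\nu=\lcm(1,\ldots,Z)$, so that $\nu\leq3^Z$. For an integer $a=a'Z+a''\geq 0$ with $0\leq a''<Z$, define the \textbf{Feldman--Matveev polynomial}
\[ \Delta_a(z)=\binom{z+Z}{Z}^{a'}\binom{z+a''}{a''}, \]
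which has degree $a$. Write $\Delta_a^{[i]}(s)$ for the coefficient of $X^i$ in $\Delta_a(s+X)$. The next lemma is standard.

\begin{lemma}\label{lem:feldman}
Let $a,i,s\geq0$ be integers.
\begin{enumerate}
\item The number $\nu^i\Delta_a^{[i]}(s)$ is an integer.
\item We have $0\leq\Delta_a^{[i]}(s)\leq\bigl(e(s+1+Z)/Z\bigr)^{a+Z}$.
\item The coefficients of $\Delta_a$ have $p$-adic absolute value at most $e^a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\leq j\leq Z$ we have
\[ \binom{\nu X}{j}=\frac{\nu X}{j}\prod_{b=1}^{j-1}\left(\frac{\nu X}{b}-1\right)\in\Z[X]. \]
Vandermonde's identity then shows that $\binom{s+j+\nu X}{j}\in\Z[X]$, which gives (1). The polynomial $\Delta_a(s+X)$ has nonnegative coefficients, so each is at most $\Delta_a(s+1)\leq\binom{s+1+Z}{Z}^{a'+1}$. This gives (2). Finally, the denominator of $\Delta_a$ has valuation at most $a/(p-1)$, and $\log p\leq p-1$, which gives (3).
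\end{proof}

\subsection{The zero estimate}

Let $G=\Ga\times\Gm^\rho$ over $\CC$, and identify $\Lie\Gm^\rho$ with $\Hom(\Z^\rho,\CC)$. The connected algebraic subgroups of $G$ are the groups $\Ga^{1-\epsilon}\times T_\Psi$. Here $\epsilon\in\{0,1\}$, the subgroup $\Psi\subseteq\Z^\rho$ is saturated, and $T_\Psi$ is the common kernel of the characters in $\Psi$. For $I\subseteq\{1,\ldots,\rho\}$ of size $\rk\Psi$, let $\Psi_I$ be the corresponding minor of a basis of $\Psi$, with $\Psi_\emptyset=1$.

\begin{theorem}[Philippon]\label{thm:philippon}
Let $L_0,\ldots,L_\rho$ and $T$ be positive integers, let $\Sigma\subset G(\CC)$ be a finite set containing the identity, and let $W$ be a subspace of $\Hom(\Z^\rho,\CC)$. Suppose that a nonzero polynomial in $X_0,\ldots,X_\rho$, of degree at most $L_i$ in $X_i$, vanishes to order greater than $(\rho+1)T$ along $\Lie\Ga\oplus W$ at every product of $\rho+1$ elements of $\Sigma$. Then there is a connected algebraic subgroup $G'=\Ga^{1-\epsilon}\times T_\Psi$, different from $G$, such that
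\[ T^{\epsilon+k'}\cdot\#(\Sigma G'/G')\cdot\sum_{I}\frac{|\Psi_I|}{\prod_{i\in I}L_i}\leq\bigl((\rho+1)!\bigr)^2L_0^{\epsilon}, \]
where $k'$ is the dimension of the image of $W$ in $\Hom(\Psi,\CC)$.
\end{theorem}

This is \cite[Th\'eor\`eme 2.1]{Phi86} for $G\subset(\mathbb{P}^1)^{\rho+1}$; see also \cite[Chapter 8]{Wal00}. There the conclusion reads
\[ \binom{T+\epsilon+k'}{\epsilon+k'}\,\#(\Sigma G'/G')\,\mathcal H(G')\leq\mathcal H(G), \]
where $\mathcal H$ denotes the degree with respect to $\mathcal O(L_0,\ldots,L_\rho)$. The projection of $T_\Psi$ to the coordinates outside $I$ has degree $|\Psi_I|$, so
\[ \mathcal H(G')=(\dim G')!\,L_0^{1-\epsilon}\sum_I|\Psi_I|\prod_{1\leq i\leq\rho,\ i\notin I}L_i . \]
Together with $\mathcal H(G)=(\rho+1)!\,L_0\cdots L_\rho$, this gives the form stated above.

\section{An estimate for simultaneous linear forms}\label{sec:simultaneous}

Given a finitely generated subgroup $\Gamma\subset\overline{\Q}^\times$, its \textbf{residual order} is the order of the image of $\{x\in\Gamma:v(x)=0\}$ in the residue field of $\CC_p$. For $\lambda\in\Z^m$ we write $\gamma^\lambda=\gamma_1^{\lambda_1}\cdots\gamma_m^{\lambda_m}$.

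\begin{proposition}\label{prop:simultaneous}
Let $\gamma_1,\ldots,\gamma_m$ be nonzero elements of a number field $F\subset\overline{\Q}$ of degree at most $D$, generating a group of residual order at most $g$. Let $A_j\geq\max(h(\gamma_j),1)$ and $B\geq3$. Let $r_1,\ldots,r_t\in\Z^m$, with $t\geq1$, have entries at most $B$ in absolute value. Suppose that $\gamma^{r_1},\ldots,\gamma^{r_t}$ are multiplicatively independent. Then
\[ V:=\min_{1\leq i\leq t}v(\gamma^{r_i}-1)\log p\leq c(m)\,D^{8m+8}\,(gA_1\cdots A_m)^{1/t}\log B, \]
where $c(m)$ is effectively computable.
\end{proposition}

The proof occupies this section. We may assume that $D$ is an integer and that $V>0$. The letter $c$ denotes effectively computable positive constants that depend only on $m$ and may change from line to line. Constants with a subscript also depend only on $m$, but are fixed.

\subsection{A lattice of principal units}

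Give $\R^m$ the Euclidean norm defined by $\|\lambda\|^2=\sum_jA_j^2\lambda_j^2$. For a subgroup $\Psi\subseteq\Z^m$, let $\vol\Psi$ be its covolume in its real span, with $\vol 0=1$. As $A_j\geq1$, we always have $\vol\Psi\geq1$. Note also that $h(\gamma^\lambda)\leq\sqrt m\,\|\lambda\|$.

Let $M_0=\{\lambda\in\Z^m:v(\gamma^\lambda)=0\}$, and let $a_j\in\Z$ be the order of $\gamma_j$ at the prime of $F$ determined by $v$. Then $|a_j|\leq Dh(\gamma_j)/\log2\leq2DA_j$. Either $M_0=\Z^m$, or $M_0$ is the kernel of the nonzero form $\sum a_j\lambda_j$, in which case
\[ \vol M_0=\frac{A_1\cdots A_m}{\gcd(a_1,\ldots,a_m)}\Bigl(\sum_j a_j^2/A_j^2\Bigr)^{1/2}. \]
In both cases $\vol M_0\leq cDA_1\cdots A_m$. The subgroup $M_1=\{\lambda:v(\gamma^\lambda-1)>0\}$ has index at most $g$ in $M_0$, and it contains the $r_i$. Put $M=qM_1$, with $q$ as in Lemma~\ref{lem:power}. Then
\begin{equation}\label{eq:volM}
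\vol M\leq cD^{2m+1}gA_1\cdots A_m.
\end{equation}

Set
\[ \theta=\max\left(\frac2{p-1},\frac1{2D\log p}\right). \]
We have $v(\gamma^\lambda-1)\geq\theta$ for all $\lambda\in M$. Moreover $\theta\log p\leq2$, and since $\theta-1/(p-1)\geq\theta/2$,
\begin{equation}\label{eq:exp}
|z^j/j!|_p\leq e^{-j/(4D)}\qquad\text{whenever }v(z)\geq\theta.
\end{equation}
Thus $u(\lambda):=\log\gamma^\lambda$ is a homomorphism $M\to\CC_p$ with $v(u(\lambda))\geq\theta$ and $\gamma^\lambda=\exp u(\lambda)$.

Let $R\subseteq M$ be the subgroup generated by $qr_1,\ldots,qr_t$. It has rank $t$, and $|u(\lambda)|_p\leq e^{-V}$ for $\lambda\in R$. By hypothesis, $\gamma^\lambda$ is not a root of unity for any nonzero $\lambda\in R$. Put
\[ Z=\lceil\log(4D^2B)\rceil,\qquad E=(m+1)!\,(4D^2B)^m, \]
so that $\log E\leq cZ$.

\begin{lemma}\label{lem:projection}
There are homomorphisms $\ell:\Z^m\to\Z^m$ and $\tilde u:M\to\CC_p$ such that:
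\begin{enumerate}
\item the kernel of $\ell$ is $\Z^m\cap\Q R$, and the coordinates of $\ell(\lambda)$ are at most $E\|\lambda\|$ in absolute value;
\item $\tilde u$ vanishes on $R$, and $|u(\lambda)-\tilde u(\lambda)|_p\leq Ee^{-V}$ for all $\lambda\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $t$ coordinates on which the vectors $qr_i$ have a nonzero determinant $\delta$. Then $|\delta|\leq E$, and so $|\delta|_p\geq1/E$. By Cramer's rule, each $\lambda\in\Z^m$ determines a unique $\pi(\lambda)\in R$ that agrees with $\delta\lambda$ in these coordinates. Put $\ell(\lambda)=\delta\lambda-\pi(\lambda)$. Up to sign, the remaining coordinates of $\ell(\lambda)$ are minors of order $t+1$ of the matrix with rows $qr_1,\ldots,qr_t,\lambda$. This proves (1).

We have $\ell(M)\subseteq M$, so we may define $\tilde u(\lambda)=u(\ell(\lambda))/\delta$. Then $u(\lambda)-\tilde u(\lambda)=u(\pi(\lambda))/\delta$, which proves (2).
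\end{proof}

\subsection{An extremal subgroup and the choice of parameters}

Let $Q=c_*D^3$, where $c_*$ is a sufficiently large integer depending only on $m$. Until the last sentence of the proof, none of the other constants depends on $c_*$. For a subgroup $\Psi\subseteq M$ define
\[ t(\Psi)=\rk(\Psi\cap R),\qquad k(\Psi)=\rk\Psi-t(\Psi),\qquad\omega(\Psi)=Q^{k(\Psi)}\vol\Psi. \]
Covolumes are norms of vectors in the exterior powers of $\Z^m$, so they form a discrete set. We may therefore choose a subgroup $\Omega\subseteq M$ with $t(\Omega)\geq1$ for which
\[ U:=\omega(\Omega)^{1/t(\Omega)} \]
is as small as possible. Write $\rho=\rk\Omega$, $\tau=t(\Omega)$ and $k=k(\Omega)$. By construction,
\begin{equation}\label{eq:extremal}
1\leq U\leq Q^{m-1}(\vol M)^{1/t},\qquad\omega(\Psi)\geq U^{t(\Psi)}\quad\text{for all }\Psi\subseteq M.
\end{equation}

By Hermite's theorem, $\Omega$ has a basis $e_1,\ldots,e_\rho$ with $\prod_i\|e_i\|\leq c_1\vol\Omega$. The subgroup $\Omega_i$ obtained by omitting $e_i$ has $t(\Omega_i)\geq\tau-1$ and $k(\Omega_i)\leq k$. Hence
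\[ U^{\tau-1}\leq\omega(\Omega_i)\leq c_1U^\tau/\|e_i\|, \]
and so $\|e_i\|\leq c_1U$.

Put $c_0=((m+1)!)^2$, and define
\begin{gather*}
H=QU,\qquad T=\lceil QH\rceil,\qquad S=Q^{m+1}Z,\\
L_0=\left\lfloor\frac{ST}{c_0Q^\tau}\right\rfloor,\qquad L_i=\left\lfloor\frac{H}{\|e_i\|}\right\rfloor\quad(1\leq i\leq\rho).
\end{gather*}
Since $Q$ is large, $L_0,\ldots,L_\rho$ are all positive. Let $N=\prod_{i=0}^\rho(L_i+1)$. From $\vol\Omega=U^\tau Q^{-k}$ we obtain
\begin{equation}\label{eq:N}
N\geq\frac{ST}{c_0Q^\tau}\cdot\frac{H^\rho}{c_1\vol\Omega}=\frac{ST\,(QH)^k}{c_0c_1}.
\end{equation}

The restriction of $\ell$ to $\Omega$ has rank $k$. Choose $k$ of its coordinates that are linearly independent on $\Omega$, and call them $\ell_1,\ldots,\ell_k$. Over any field of characteristic zero, they form a basis of the linear forms on $\Omega$ that vanish on $\Omega\cap R$. In particular, $\tilde u|_\Omega$ is a $\CC_p$-linear combination of them.

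\subsection{The interpolation matrix}

Put $S'=(m+1)S$ and $T'=(m+1)T$. We define a matrix $\mathcal M$ with entries in $F$. Its $N$ columns are indexed by the pairs $(a,\lambda)$ with
\[ 0\leq a\leq L_0,\qquad\lambda=x_1e_1+\cdots+x_\rho e_\rho,\quad0\leq x_i\leq L_i. \]
Its rows are indexed by the tuples $(s,i,j_1,\ldots,j_k)$ with $0\leq s\leq S'$ and $0\leq i,j_1,\ldots,j_k\leq T'$. The entries are
\begin{equation}\label{eq:entry}
\nu^i\Delta_a^{[i]}(s)\binom{\ell_1(\lambda)}{j_1}\cdots\binom{\ell_k(\lambda)}{j_k}\,\gamma^{s\lambda}.
\end{equation}
By Lemma~\ref{lem:feldman}(1), the factor in front of $\gamma^{s\lambda}$ is a rational integer.

\begin{lemma}\label{lem:rank}
The matrix $\mathcal M$ has rank $N$.
\end{lemma}

\begin{proof}
Embed $F$ in $\CC$, and identify $\Omega$ with $\Z^\rho$ by means of the basis $e_i$. Let $W$ be the span of $\ell_1,\ldots,\ell_k$ in $\Hom(\Omega,\CC)$, and let $\xi=(1,\gamma^{e_1},\ldots,\gamma^{e_\rho})\in\Ga\times\Gm^\rho$. Let $\Sigma$ consist of the points $\xi^s=(s,\gamma^{se_1},\ldots,\gamma^{se_\rho})$ with $0\leq s\leq S$.

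A linear relation between the columns of $\mathcal M$ gives a nonzero combination of the polynomials $\Delta_a(X_0)X^\lambda$. The invariant derivation attached to $\ell_b$ multiplies $X^\lambda$ by $\ell_b(\lambda)$. This combination therefore vanishes to order greater than $T'$ along $\Lie\Ga\oplus W$ at $\xi^s$ for $0\leq s\leq S'$. Let $G'$, $\epsilon$ and $\Psi\subseteq\Omega$ be given by Theorem~\ref{thm:philippon}.

The image of $W$ in $\Hom(\Psi,\CC)$ has dimension $k(\Psi)$. Expanding the exterior product of a basis of $\Psi$ in terms of the $e_i$, we find
\[ \vol\Psi\leq\sum_I|\Psi_I|\prod_{i\in I}\|e_i\|\leq H^{\rk\Psi}\sum_I\frac{|\Psi_I|}{\prod_{i\in I}L_i}. \]
Since $T\geq QH$, the zero estimate yields
\begin{equation}\label{eq:obstruction}
T^\epsilon\cdot\#(\Sigma G'/G')\cdot\omega(\Psi)\leq c_0H^{t(\Psi)}L_0^\epsilon.
\end{equation}

Suppose first that $\epsilon=0$ and $t(\Psi)=0$. Then $\Psi\neq0$, because $G'\neq G$. Thus $\omega(\Psi)\geq Q>c_0$, which contradicts \eqref{eq:obstruction}.

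In all other cases $\xi$ has infinite order modulo $G'$. If $\epsilon=1$, this is seen from the first coordinate. If $t(\Psi)\geq1$, it holds because $\Psi$ contains a nonzero element of $R$. Hence $\#(\Sigma G'/G')=S+1$, and \eqref{eq:extremal} and \eqref{eq:obstruction} give
\[ (S+1)T^\epsilon\leq c_0Q^{t(\Psi)}L_0^\epsilon\leq c_0Q^\tau L_0^\epsilon. \]
For $\epsilon=1$ this contradicts the definition of $L_0$. For $\epsilon=0$ it contradicts $S\geq Q^{m+1}$.
\end{proof}

Fix a nonzero $N\times N$ minor $\mathcal D$ of $\mathcal M$.

\begin{lemma}\label{lem:height}
We have $h(\mathcal D)\leq cN\,ST\,(\log Q)/Q$.
\end{lemma}

\begin{proof}
Each $\lambda$ indexing a column has $\|\lambda\|\leq mH$. So $h(\gamma^\lambda)\leq cH$ and $|\ell_b(\lambda)|\leq mEH$. As $H\leq T'$, it follows that
\[ \left|\binom{\ell_b(\lambda)}{j_b}\right|\leq\binom{|\ell_b(\lambda)|+T'}{T'}\leq\bigl(e(1+mE)\bigr)^{T'}\leq e^{cTZ}. \]
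By Lemma~\ref{lem:feldman}(2) and the bound $\nu\leq3^Z$, the integer factor in \eqref{eq:entry} is thus at most $\exp(cTZ+c(L_0+Z)\log Q)$ in absolute value. At any place $w$ of $F$, the factor $\gamma^{s\lambda}$ is bounded throughout its column by $\max(1,|\gamma^\lambda|_w)^{S'}$. Expanding the determinant, we obtain
\[ h(\mathcal D)\leq N\log N+cN\bigl(TZ+(L_0+Z)\log Q+SH\bigr). \]
Now $N\leq(ST+1)(H+1)^m$, so $\log N\leq c(S+T)$. Each of $S$, $T$, $Z$, $TZ$, $L_0$ and $SH$ is at most $ST/Q$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:small}
If $V\geq2ST$, then $|\mathcal D|_p\leq\exp(-N\,ST/(cD))$.
\end{lemma}

\begin{proof}
We show that $\mathcal M$ is $p$-adically close to a matrix of rank at most $N/2$.

Since $Q$ is large, $ST\geq\max(\log E,2)$. Lemma~\ref{lem:projection} then gives
\[ |u(\lambda)-\tilde u(\lambda)|_p\leq e^{-ST}\leq p^{-\theta}, \]
and in particular $v(\tilde u(\lambda))\geq\theta$. Replacing $\gamma^{s\lambda}=\exp(su(\lambda))$ by $\exp(s\tilde u(\lambda))$ therefore changes each entry of $\mathcal M$ by at most $e^{-ST}$.

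Next, write
\[ \varphi_{a,\lambda}(z):=\Delta_a(z)\exp(z\tilde u(\lambda))=\sum_{\kappa\geq0}y_\kappa(a,\lambda)z^\kappa. \]
By Lemma~\ref{lem:feldman}(3) and \eqref{eq:exp},
\begin{equation}\label{eq:coefficients}
|y_\kappa(a,\lambda)|_p\leq\exp\bigl(2L_0-\kappa/(4D)\bigr).
\end{equation}
Comparing coefficients of $X^i$ in the identity
\[ \Delta_a(s+X)\exp(s\tilde u(\lambda))=\exp(-X\tilde u(\lambda))\,\varphi_{a,\lambda}(s+X) \]
gives
\begin{equation}\label{eq:expansion}
\Delta_a^{[i]}(s)\exp(s\tilde u(\lambda))=\sum_{b=0}^i\frac{(-\tilde u(\lambda))^{i-b}}{(i-b)!}\sum_{\kappa\geq b}\binom{\kappa}{b}s^{\kappa-b}\,y_\kappa(a,\lambda).
\end{equation}

Put $c_2=2c_0c_1(5m+5)^m$ and $J=\lfloor ST/c_2\rfloor$. Let $\mathcal M_0$ be the matrix obtained by making the replacement above and then discarding the terms with $\kappa\geq J$ in \eqref{eq:expansion}. Since $L_0\leq ST/Q$ and $c_*$ is large, we have
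\[ \frac J{4D}-2L_0\geq\frac{ST}{8c_2D}. \]
By \eqref{eq:exp} and \eqref{eq:coefficients}, the entries of $\mathcal M-\mathcal M_0$ have absolute value at most $\exp(-ST/(8c_2D))$. In particular the entries of $\mathcal M_0$, like those of $\mathcal M$, have absolute value at most $1$.

Recall that $\tilde u|_\Omega$ is a linear combination of $\ell_1,\ldots,\ell_k$. Every row of $\mathcal M_0$, viewed as a function of $(a,\lambda)$, therefore lies in the $\CC_p$-span of the functions
\[ y_\kappa(a,\lambda)\,\ell_1(\lambda)^{\mu_1}\cdots\ell_k(\lambda)^{\mu_k},\qquad0\leq\kappa<J,\quad0\leq\mu_1,\ldots,\mu_k\leq2T'. \]
As $2T'+1\leq(5m+5)QH$, inequality \eqref{eq:N} shows that
\[ \rk\mathcal M_0\leq J(2T'+1)^k\leq N/2. \]
Finally, expand $\mathcal D$ multilinearly in its rows, using $\mathcal M=\mathcal M_0+(\mathcal M-\mathcal M_0)$. Each nonzero term takes at least $N/2$ of its rows from $\mathcal M-\mathcal M_0$. Hence $|\mathcal D|_p\leq\exp(-N\,ST/(16c_2D))$.
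\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:simultaneous}]
Suppose that $V\geq2ST$. Then Lemmas~\ref{lem:height} and~\ref{lem:small}, together with \eqref{eq:liouville}, give $Q/\log Q\leq cD^2$. This is false for every $D\geq1$ once $c_*$ is large enough. Hence, by \eqref{eq:extremal},
\[ V<2ST\leq4Q^{m+3}ZU\leq4Q^{2m+2}Z\,(\vol M)^{1/t}. \]
The proposition follows on inserting $Q=c_*D^3$, the bound $Z\leq cD\log B$, and \eqref{eq:volM}.
\end{proof}

\section{Frobenius conjugates and the proof of the main theorem}\label{sec:frobenius}

We return to the notation of the Introduction, and choose the embedding $\overline{\Q}\subset\CC_p$ so that it induces $\fp$ on $K$. We may assume that $v(\Lambda-1)>0$, and then $\ord_\fp(\Lambda-1)\leq d\,v(\Lambda-1)$. If $\Lambda$ is a root of unity, then $v(\Lambda-1)\leq1/(p-1)$ and both parts of Theorem~\ref{thm:main} are clear. We assume from now on that it is not.

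Let $L$ be the Galois closure of $K$ over $\Q$. The decomposition group of $v$ in $\Gal(L/\Q)$ maps onto the Galois group of the residue field. So there is an element $\sigma\in\Gal(L/\Q)$ such that, for $x\in L$,
\begin{equation}\label{eq:frobenius}
v(\sigma x)=v(x),\qquad\text{and}\qquad v(\sigma x-x^p)>0\ \text{ if }v(x)\geq0.
\end{equation}
We let $\Z[X]$ act on $L^\times$ through $\sigma$, and write this action exponentially. The set of $x\in L^\times$ with $v(x-1)\geq v(\Lambda-1)$ is a group stable under $\sigma$. Therefore
\begin{equation}\label{eq:conjugates}
v(\Lambda^{\Theta(\sigma)}-1)\geq v(\Lambda-1)\qquad\text{for all }\Theta\in\Z[X].
\end{equation}

Let $o\leq d!$ be the order of $\sigma$. For $r\mid o$, let $\Phi_r$ be the $r$th cyclotomic polynomial, and put $\Theta_r=(X^o-1)/\Phi_r$.

\begin{lemma}\label{lem:component}
There is a divisor $r$ of $o$ such that, with $t=\deg\Phi_r$, the following hold.
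\begin{enumerate}
\item The $t$ numbers $\Lambda^{\sigma^j\Theta_r(\sigma)}$, for $0\leq j<t$, are multiplicatively independent.
\item Every finitely generated subgroup of $(L^\times)^{\Theta_r(\sigma)}$ has residual order at most $(p+1)^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomials $\Theta_r$ have no common root, so the ideal they generate in $\Z[X]$ contains a nonzero integer. As $\Lambda$ is not a root of unity, there is an $r$ for which $\Lambda_0:=\Lambda^{\Theta_r(\sigma)}$ is not a root of unity.

The annihilator of $\Lambda_0$ in $\Z[X]$ is an ideal that contains $\Phi_r$ and contains no nonzero integer. Since $\Phi_r$ is irreducible over $\Q$, this ideal contains no nonzero polynomial of degree less than $t$. This proves (1).

Every $x\in(L^\times)^{\Theta_r(\sigma)}$ satisfies $x^{\Phi_r(\sigma)}=1$. If $v(x)=0$, then by \eqref{eq:frobenius} its residue $\bar x$ satisfies $\bar x^{\Phi_r(p)}=1$. This equation has at most $\Phi_r(p)\leq(p+1)^t$ solutions in a field, which proves (2).
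\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $r$ and $t$ from Lemma~\ref{lem:component}, and consider the $m=nt$ elements
\[ \gamma_{ij}=\alpha_i^{\sigma^j\Theta_r(\sigma)}\qquad(1\leq i\leq n,\ 0\leq j<t) \]
of $L$. The polynomial $\Theta_r$ is monic with all its roots on the unit circle, so the absolute values of its coefficients have sum at most $2^o$. Hence $h(\gamma_{ij})\leq2^oA_i$. The $\gamma_{ij}$ generate a group of residual order at most $(p+1)^t$, and the $t$ products
\[ \gamma_{1j}^{b_1}\cdots\gamma_{nj}^{b_n}=\Lambda^{\sigma^j\Theta_r(\sigma)} \]
are multiplicatively independent. By \eqref{eq:conjugates} and Proposition~\ref{prop:simultaneous} with $D=d!$,
\begin{align*}
v(\Lambda-1)\log p&\leq c(m)D^{8m+8}\Bigl((p+1)^t\prod_{i=1}^n(2^oA_i)^t\Bigr)^{1/t}\log B\\
&=c(m)D^{8m+8}\,2^{on}\,(p+1)\,A_1\cdots A_n\log B.
\end{align*}
Since $o\leq d!$ and $m\leq n\cdot d!$, this is the required bound.
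\end{proof}

For part (b) we avoid the Galois closure by using a single conjugate.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Put $\gamma_i=\alpha_i^p/\sigma(\alpha_i)$. These numbers lie in the compositum of $K$ and $\sigma(K)$, which has degree at most $d^2$, and $h(\gamma_i)\leq(p+1)A_i$.

Every element of the group they generate has the form $x=y^p/\sigma(y)$ with $y\in K^\times$, and $v(x)=(p-1)v(y)$. So if $v(x)=0$, then $v(y)=0$, and $x$ has residue $1$ by \eqref{eq:frobenius}. The residual order is therefore $1$.

The product $\gamma_1^{b_1}\cdots\gamma_n^{b_n}=\Lambda^p/\sigma(\Lambda)$ has height at least $(p-1)h(\Lambda)>0$, so it is not a root of unity. By \eqref{eq:conjugates} and Proposition~\ref{prop:simultaneous} with $m=n$, $t=g=1$ and $D=d^2$,
\[ v(\Lambda-1)\log p\leq c(n)\,d^{16n+16}(p+1)^nA_1\cdots A_n\log B. \]
Multiplying by $d/\log p$ gives the result.
\end{proof}

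\section{Diophantine applications}\label{sec:applications}

We normalise the absolute values $\|\cdot\|_w$ of $K$ so that the product formula holds and
\[ d\,h(z)=\sum_w\log\max(1,\|z\|_w)=\sum_w\log\max(1,\|z\|_w^{-1}) \]
for $z\in K^\times$. Put $p_w=p$ if $w$ lies over the prime $p$, and $p_w=1$ if $w$ is archimedean. In the notation of the Introduction, every place $w$ then satisfies
\begin{equation}\label{eq:allplaces}
-\log\|\Lambda-1\|_w\leq C(n,d)\,p_w\,A_1\cdots A_n\log B,
\end{equation}
with $C(n,d)$ effectively computable. At finite places this is Theorem~\ref{thm:main}(a). At archimedean places it is the usual lower bound for complex linear forms in logarithms \cite{BW93,Mat00}.

\subsection{Unit equations}

\begin{proof}[Proof of Corollary~\ref{cor:sunit}]
Here the constants $c$ are effective and depend only on $K$ and $s$. Fix fundamental units $\eta_j$ of $K$, let $h_K$ be the class number, and let $\fp_1,\ldots,\fp_s$ be the prime ideals in $S$. A nonzero principal integral ideal $\mathfrak a$ has a generator of height at most $c(1+\log\Nm\mathfrak a)$. In particular $\fp_i^{h_K}$ has a generator $\pi_i$ with $h(\pi_i)\leq c\log p_i$, and every $S$-unit $z$ can be written as
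\begin{equation}\label{eq:decomposition}
z=\delta\prod_i\pi_i^{m_i}\prod_j\eta_j^{u_j},
\end{equation}
where $m_i=\lfloor\ord_{\fp_i}(z)/h_K\rfloor$ and $h(\delta)\leq c\log P$. We have $|m_i|\log p_i\leq c(h(z)+\log P)$. The height of $\prod_j\eta_j^{u_j}$ satisfies a bound of the same shape, and hence so do all the exponents in \eqref{eq:decomposition}.

Let $X=\max(h(x),h(y))$. We may assume that $X$ exceeds a large constant times $H+\log P$. The equation gives $|h(x)-h(y)|\leq3H$, so both heights are at least $X/2$. As $x$ and $y$ are $S$-units, there are places $w_1,w_2,w_3\in S$ such that
\[ \|ax\|_{w_1}\leq e^{-X/c},\qquad\|by\|_{w_2}\leq e^{-X/c},\qquad\|(ax)^{-1}\|_{w_3}\leq e^{-X/c}. \]
These places are distinct, because $ax+by=1$ and $X$ is large. So one of them, say $w$, has $p_w\leq P_3$.

The three small quantities are of the form $1-\Lambda$, with $\Lambda=by$, $ax$ and $-by/(ax)$ respectively. Write the relevant $S$-unit $y$, $x$ or $y/x$ as in \eqref{eq:decomposition}, and absorb the coefficient $b$, $a$ or $-b/a$ into $\delta$. Then \eqref{eq:allplaces} at $w$ gives
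\[ X\leq cP_3(H+\log P)(\log P)^s\log X\leq cP_3H(\log P)^{s+1}\log X. \]
It follows that $X\leq cP_3H(\log P)^{s+2}\log(2H)$.
\end{proof}

\subsection{Thue--Mahler equations}

\begin{proof}[Proof of Corollary~\ref{cor:thue}]
Write $F=a_0\prod_i(X-\vartheta_iY)$ over its splitting field $K$. Let $S$ consist of the archimedean places of $K$ and the primes dividing $2a_0F(x,y)$. Its size is bounded in terms of $F$ and $s$, and the rational primes below it are at most $\max(P,|a_0|)$.

The numbers $z_i=x-\vartheta_iy$ are $S$-integers whose product is an $S$-unit, so each is an $S$-unit. They satisfy Siegel's identity
\[ \frac{\vartheta_2-\vartheta_3}{\vartheta_2-\vartheta_1}\cdot\frac{z_1}{z_3}+\frac{\vartheta_3-\vartheta_1}{\vartheta_2-\vartheta_1}\cdot\frac{z_2}{z_3}=1. \]
Corollary~\ref{cor:sunit} gives $h(z_1/z_3)\leq C(F,s,\eps)P^{1+\eps}$. Now $z_1/z_3$ is the image of $(x:y)$ under a fixed automorphism of $\mathbb P^1$. Its height therefore differs from $\log\max(|x|,|y|)$ by an amount bounded effectively in terms of $F$.
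\end{proof}

\subsection{Binary recurrences}

\begin{proof}[Proof of Corollary~\ref{cor:recurrence}]
Here the constants $c$ depend on $K,a,b,\alpha,\beta$. Put $\Lambda=-(a/b)(\alpha/\beta)^k$, so that $a\alpha^k+b\beta^k=b\beta^k(1-\Lambda)$. Since $h(\alpha/\beta)>0$, for large $k$ we have $\Lambda\neq1$ and $h(1-\Lambda)\geq k/c$.

Let $P$ be the largest prime factor of $2\Nm_{K/\Q}(a\alpha^k+b\beta^k)$. As $b\beta^k$ is integral, every prime ideal with $\ord_\fp(1-\Lambda)>0$ lies over a prime $p\leq P$. Summing \eqref{eq:allplaces} over these prime ideals and the archimedean places, and using Chebyshev's estimate, we find
\[ k\leq c\Bigl(1+\sum_{p\leq P}p\Bigr)\log k\leq c\,\frac{P^2}{\log P}\log k. \]
Hence $P\geq\sqrt k/c$. For large $k$ this forces $P>2$, so $P$ divides the norm.
\end{proof}

\section{How much dependence on the prime remains}\label{sec:remains}

Theorem~\ref{thm:main} settles both parts of Question~\ref{q:main}, but it leaves three things undone.

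First, the factor $p$ itself remains. When $K=\Q$ there are no conjugates to use, so the method cannot reduce it. Taking $n=1$, $\alpha_1=2$ and $b_1=p-1$ shows that any smaller exponent in part (a) would give a power saving over the trivial bound for $\ord_p(2^{p-1}-1)$.

Second, we do not obtain a single bound that is both linear in $p$ and polynomial in $d$ for every fixed $n$. Part (a) works with $nt$ logarithms in the Galois closure, and the constant $C_1(n,d)$ produced by the proof grows faster than any polynomial in $d$. Part (b) avoids this, but pays a factor $p$ for each logarithm.

Third, the constants are effective but have not been made explicit. We have not tried to match the singly exponential dependence on $n$ in \cite{Yu07,Yu13}. This is why the number of primes is held fixed in Corollaries~\ref{cor:sunit} and~\ref{cor:thue}.

\end{document}
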